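\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\F{\mathcal{F}}
\def\M{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cR{\mathcal{R}}
\def\X{\mathcal{X}}
\def\O{\mathcal{O}}
\def\calK{\mathcal{K}}
\def\OHF{{\mathcal{O}_{H_\F}}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\R{\mathbb{R}}
\def\bbC{\mathbb{C}}
\def\op{{\operatorname{op}}}
\def\id{{\operatorname{id}}}
\def\K{{\operatorname{K}}}
\def\KK{{\operatorname{KK}}}
\def\SL{{\operatorname{SL}}}
\def\Tr{\operatorname{Tr}}
\def\Prim{\operatorname{Prim}}
\def\omax{\otimes_{\max}}

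\title{On exact purely infinite simple $C^*$-algebras\\
and their opposite algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Kirchberg algebra satisfying the UCT is isomorphic to its opposite algebra.
We show that this symmetry is lost when nuclearity is weakened to exactness.
Using the universal relations of a Cuntz--Pimsner algebra over an essential extension by the compact operators, we construct, in the $\KK$-class of every unital Kirchberg algebra, a separable exact purely infinite simple $C^*$-algebra which is not Morita equivalent to its opposite.
This answers two questions of Phillips and Viola.
We also construct a separable exact purely infinite simple $C^*$-algebra which is not $\KK$-equivalent to its opposite, and whose tensor product with $\O_2$ is not isomorphic to its opposite.
\end{abstract}

{\it Mathematics Subject Classification}: Primary 46L35; Secondary 46L80, 19K35, 46L36.

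{\it Keywords and phrases}: opposite algebra, purely infinite $C^*$-algebra, Cuntz--Pimsner algebra, KK-equivalence, property (T).

\section{Introduction}

We prove two theorems about opposite algebras.
The first gives separable exact purely infinite simple $C^*$-algebras, with arbitrary $\K$-theory, which are not isomorphic to their opposites.
The second gives one which is not even $\KK$-equivalent to its opposite.
In both cases the algebra is built from a subalgebra and a family of isometries lying under a minimal projection, following Matsumoto and Sogabe \cite{MS2}.

The opposite $A^\op$ of a $C^*$-algebra $A$ is obtained by reversing the multiplication.
It has the same $\K$-groups, traces and Cuntz semigroup as $A$, so an algebra with $A\not\cong A^\op$ marks a limit of classification by such invariants.
Connes \cite{Connes75} found factors with this property.
Phillips \cite{Ph04} gave the first simple separable example, and Phillips and Viola \cite{PV1}, \cite{PV2} gave exact ones.
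These $C^*$-algebras are distinguished from their opposites by the II$_1$ factor of their unique trace, a method which is unavailable for purely infinite algebras.
Phillips and Viola asked whether a simple separable purely infinite example exists \cite[Question 8.2]{PV1}, and whether it can be unital and exact \cite[Question 7.4]{PV2}.
See \cite{DHP} for equivariant examples and \cite{FH} for nonseparable ones.

Matsumoto and Sogabe \cite{MS1}, \cite{MS2} start from a unital $C^*$-algebra $\F$ having the compact operators $\calK$ as an essential ideal, and a minimal projection $f\in\calK$.
They present Kumjian's algebra $\OHF$ \cite{Kumjian} by $\F$ and isometries with orthogonal ranges under $f$, and then pass to the corner $f\OHF f$.
If $\F$ is nuclear and satisfies the UCT, the corner depends only on $(\K_0(\F),[f]_0,\K_1(\F))$.
Our starting point is that, for nonnuclear $\F$, the same relations force the corner to remember much more.
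Put
\begin{equation}\label{eq:J}
J(A,B):=\ker(A\omax B\to A\otimes_{\min}B).
\end{equation}
The ideal $J(\F,B)$ annihilates $f$, and hence all the isometries.
It therefore survives in the simple algebra, up to Morita equivalence, and we can store a Dixmier--Douady class in it.
This answers both questions.

\begin{theorem}\label{thm:main1}
For every unital Kirchberg algebra $\B$ there is a unital separable exact purely infinite simple $C^*$-algebra $\A$ such that:
\begin{enumerate}
\item some $\KK$-equivalence from $\A$ to $\B$ takes $[1_\A]_0$ to $[1_\B]_0$;
\item $\A$ is not Morita equivalent to $\A^\op$.
\end{enumerate}
\end{theorem}

If $\B$ satisfies the UCT, this algebra $\A$ is still $\KK$-equivalent to $\A^\op$.
To our knowledge, no separable $C^*$-algebra, simple or not, was previously known to be $\KK$-inequivalent to its opposite.
In the second half of the paper we obtain one by taking $\F/\calK$ to be a twisted group algebra.

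\begin{theorem}\label{thm:main2}
There is a unital separable exact purely infinite simple $C^*$-algebra $\A$ such that:
\begin{enumerate}
\item $\A$ is not $\KK$-equivalent to $\A^\op$;
\item for every nonzero unital separable nuclear $C^*$-algebra $Z$, in particular for $Z=\O_2$, the algebra $\A\otimes Z$ is not Morita equivalent to its opposite.
\end{enumerate}
\end{theorem}

The functor $A\mapsto A^\op$ preserves homotopies, stabilization and split extensions, so it descends to $\KK$.
Untwisted groupoid $C^*$-algebras are isomorphic to their opposites \cite{BS}.
Hence we have the following.

\begin{corollary}
The algebra of Theorem \ref{thm:main2} is not $\KK$-equivalent to the full or reduced $C^*$-algebra of any second countable locally compact Hausdorff groupoid with a Haar system.
\end{corollary}

\begin{remark}
{\bf 1.} A nuclear algebra satisfying Theorem \ref{thm:main1} (ii) and the same purely infinite simple hypotheses, or satisfying Theorem \ref{thm:main2} (i), would fail the UCT.
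We make no claim about that case.

{\bf 2.} The use of the ideal \eqref{eq:J} and of a Kazhdan projection in it goes back to Skandalis \cite{Skandalis}; see \cite{MA} for a recent application.
Dixmier--Douady classes distinguish algebras from their opposites in \cite{Ph01} (cf. \cite{DHP}).
Fibre products of Rips groups were used by Chifan, Das and Khan \cite{CDK} to obtain rigid property (T) factors.
Donvil and Vaes \cite{DV} recover $2$-cocycles from finite bimodules for other groups.
\end{remark}

We do not include the UCT in the definition of a Kirchberg algebra.
The symbol $\otimes$ denotes the minimal tensor product, $\M(A)$ the multiplier algebra, and $\sim$ Morita equivalence, which for separable algebras is stable isomorphism.
Homomorphisms of $C^*$-algebras preserve adjoints but need not be unital.

\section{Review of the Cuntz--Pimsner algebra $\OHF$}\label{sec:review}

Let $H$ be a separable infinite dimensional Hilbert space and $\F$ a separable $C^*$-algebra with $\calK(H)+\bbC1\subset\F\subset B(H)$.
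Fix a rank one projection $f$.
Consider the Hilbert bimodule
\[
H_\F=H\otimes\ell^2(\N)\otimes\F
\]
over $\F$, with the left action on the factor $H$.
The creation operators $T_\xi$, $\xi\in H_\F$, on the Fock module $\mathcal E_\F=\bigoplus_{n\ge0}H_\F^{\otimes n}$ generate the Toeplitz algebra of $H_\F$.
It coincides with the Cuntz--Pimsner algebra $\OHF$ \cite[Proposition 2.1]{Kumjian}.

As a right module, $\mathcal E_\F\cong\ell^2\otimes\F$, with the summand $n=0$ as the first coordinate.
Thus we have a unital inclusion
\begin{equation}\label{eq:fock}
\OHF\subset\M(\calK\otimes\F),
\end{equation}
and taking the $(1,1)$ entry is a conditional expectation $E_\F:\OHF\to\F$.
We need the following known facts.

\begin{proposition}\label{prop:known}
\begin{enumerate}
\item $\OHF$ is generated by $\F$ and isometries $S_j$, $j\in\N$, whose range projections are mutually orthogonal and dominated by $f$ \cite[Lemma 3.1, Theorem 3.5]{MS2}.
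\item $\OHF$ is simple and purely infinite \cite[Theorem 2.8]{Kumjian}.
\item The inclusion $\F\subset\OHF$ is a $\KK$-equivalence \cite[Corollary 4.5]{Pimsner}.
\item If $\F$ is exact, so is $\OHF$ \cite{DS}.
\end{enumerate}
\end{proposition}

We put $\A_\F:=f\OHF f$.
This algebra is unital, separable, purely infinite and simple, and $\A_\F\sim\OHF$.

We also use the universal property of Toeplitz algebras \cite[Theorem 3.4]{Pimsner}.
Let $X$ be a full Hilbert bimodule over $D$ with faithful left action.
Suppose that a homomorphism $\sigma$ on $D$ and a $\sigma$-bimodule map $\tau$ on $X$, with values in a $C^*$-algebra, satisfy $\tau(\xi)^*\tau(\eta)=\sigma(\langle\xi,\eta\rangle)$.
Then $T_\xi\mapsto\tau(\xi)$ extends to a homomorphism on the Toeplitz algebra of $X$.

\section{Universality of $\OHF$ and maximal tensor products}

In this section all algebras are separable, and $B$ is unital.

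\begin{lemma}\label{lem:J}
\begin{enumerate}
\item If $Z$ is nuclear, then $J(A\otimes Z,B)=J(A,B)\otimes Z$.
In particular $A\sim A'$ implies $J(A,B)\sim J(A',B)$.
\item $J(A^\op,B^\op)=J(A,B)^\op$.
\item The functor $J(\,\cdot\,,B)$ takes semisplit extensions to short exact sequences.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) We have $(A\otimes Z)\omax B=(A\omax B)\otimes Z$, and $Z$ is exact.
For the second assertion take $Z=\calK$.

(ii) Both tensor norms are compatible with taking opposites.

(iii) Both tensor products with $B$ preserve exactness of a semisplit extension.
The maps from the maximal to the minimal products are surjective, so the snake lemma applies.
\end{proof}

Because of $E_\F$, we may regard $\F\omax B$ as a subalgebra of $\OHF\omax B$.

\begin{proposition}\label{prop:hereditary}
$J(\F,B)$ is a full hereditary subalgebra of $J(\OHF,B)$.
Consequently $J(\A_\F,B)\sim J(\F,B)$.
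\end{proposition}
\begin{proof}
Write $J=J(\F,B)$.
The ideal $\calK(H)\otimes B$ of $\F\omax B$ maps injectively into $\F\otimes B$, so it is orthogonal to $J$.
Since $S_j=fS_j$, we obtain
\begin{equation}\label{eq:annihilate}
J(S_j\otimes1)=0=(S_j^*\otimes1)J,\qquad j\in\N.
\end{equation}
As $f$ is minimal, $S_i^*aS_j=S_i^*fafS_j$ is a scalar for $a\in\F$.
Hence $\OHF$ is the closed span of the words
\[
w=a_0S_{i_1}a_1\cdots S_{i_k}a_k\,S_{j_1}^*b_1\cdots S_{j_l}^*b_l,
\qquad a_r,b_r\in\F,\quad k,l\ge0.
\]
By \eqref{eq:annihilate}, $J(w\otimes b)J=0$ for $b\in B$ unless $k=l=0$, in which case this set lies in $J$.
Thus $J$ is hereditary in $\OHF\omax B$.

Let $I$ be the ideal generated by $J$.
Clearly $I\subset J(\OHF,B)$.
Put $Q=(\OHF\omax B)/I$.
The natural map $\F\omax B\to Q$ descends to a homomorphism $\sigma:\F\otimes B\to Q$.
Consider the exterior tensor product $H_\F\otimes B$, a Hilbert bimodule over $\F\otimes B$.
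On algebraic tensors define $\tau(\xi\otimes b)=T_\xi\otimes b+I$.
Then $\tau(\zeta)^*\tau(\zeta')=\sigma(\langle\zeta,\zeta'\rangle)$, so $\tau$ extends to a $\sigma$-bimodule map on $H_\F\otimes B$.

The Fock module of $H_\F\otimes B$ is $\mathcal E_\F\otimes B$, so its Toeplitz algebra is $\OHF\otimes B$.
By universality we get a homomorphism $\OHF\otimes B\to Q$.
On generators it is inverse to the natural surjection $Q\to\OHF\otimes B$.
Hence $I=J(\OHF,B)$.
The last assertion follows from Lemma \ref{lem:J} (i).
\end{proof}

A homomorphism $\phi:A\to\M(\calK\otimes D)$ induces a homomorphism
\[
\phi\otimes\id:A\omax B\to\M(\calK\otimes(D\omax B)).
\]
The same holds for the minimal products, so the matrix entries of $(\phi\otimes\id)(x)$ lie in $J(D,B)$ whenever $x\in J(A,B)$.
Let
\[
\gamma:\OHF\to\M(\calK\otimes(\F/\calK(H)))
\]
be the unital homomorphism obtained from \eqref{eq:fock} and the quotient map of $\F$.

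\begin{corollary}\label{cor:gamma}
$\gamma\otimes\id$ is injective on $J(\OHF,B)$.
\end{corollary}
\begin{proof}
If $x\in J(\F,B)$ lies in the kernel, the $(1,1)$ entry shows that $x\in\calK(H)\otimes B$, and hence $x=0$.
An ideal which meets a full hereditary subalgebra trivially is zero.
\end{proof}

\section{Minimal projections and Dixmier--Douady classes}\label{sec:DD}

Let $\Lambda$ be an infinite discrete group with property (T), and $\omega$ a normalized circle valued $2$-cocycle on it.
Let $C=C_r^*(\Lambda,\omega)$, with canonical unitaries $u_g$.
Fix a finite generating set of $\Lambda$ containing the identity.
Let $w_1,\dots,w_d$ be the list of the $u_g$ and $u_g^*$ for $g$ in this set.
The map $g\mapsto u_g\otimes(u_g^*)^\op$ is a unitary representation of $\Lambda$.
By property (T), the norm limit
\begin{equation}\label{eq:kazhdan}
P_C:=\lim_{k\to\infty}Y^k,\qquad
Y:=\frac1d\sum_{i=1}^d w_i\otimes(w_i^*)^\op\in C\omax C^\op,
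\end{equation}
exists.
On a Hilbert space with commuting left and right actions of $C$, it acts as the projection onto the {\it central vectors}, that is, the vectors $\xi$ with $a\xi=\xi a$ for all $a\in C$.

\begin{lemma}\label{lem:kazhdan}
$P_C$ is a nonzero projection in $J(C,C^\op)$.
If $C$ has a unique tracial state, then $P_C(C\omax C^\op)P_C=\bbC P_C$.
\end{lemma}
\begin{proof}
The standard bimodule $\ell^2(\Lambda)$ has a nonzero central vector.
On $\ell^2(\Lambda)\otimes\ell^2(\Lambda)$, where $C\otimes C^\op$ acts faithfully, there is none, since $\Lambda$ is infinite.
This proves the first assertion.

Let $\varphi$ be a state with $\varphi(P_C)=1$.
Its GNS vector $\xi$ is central.
Hence $\tau(a)=\langle a\xi,\xi\rangle$ is a tracial state and $\varphi(a\otimes b^\op)=\tau(ab)$.
If the trace is unique, the corner thus has only one state.
\end{proof}

A minimal projection makes it possible to cancel a tensor factor.

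\begin{lemma}\label{lem:cancel}
Let $J_1,J_2$ be separable $C^*$-algebras, and suppose that $eJ_2e=\bbC e$ for some nonzero projection $e\in J_2$.
Let $Z_1,Z_2$ be separable continuous trace algebras whose spectra $X_1,X_2$ are closed connected manifolds of the same dimension.
If $J_1\otimes Z_1\sim J_2\otimes Z_2$, then $Z_1\sim Z_2$.
\end{lemma}
\begin{proof}
The ideal generated by $e$ is Morita equivalent to $\bbC$.
Hence $J_1\otimes Z_1$ has an ideal $I\sim Z_2$.
It corresponds to an open set $U\subset\Prim(J_1)\times X_1$ homeomorphic to $X_2$.

For $y\in\Prim(J_1)$ put $U_y=\{x\in X_1\mid(y,x)\in U\}$, an open subset of $X_1$.
By invariance of domain, $\{y\}\times U_y$ is open in $U$.
Since $U$ is connected, $U=\{y\}\times U_y$ for a single $y$, which is then an open point.
The set $U_y$ is compact and open, so $U_y=X_1$.
Thus $I=I_y\otimes Z_1$ for a simple ideal $I_y$ of $J_1$.
As $I$ is of type I, the algebra $I_y$ is elementary.
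Therefore $Z_1\sim I\sim Z_2$.
\end{proof}

\begin{lemma}\label{lem:poincare}
Let $X$ be the Poincar\'e homology sphere, and let $Z$ be the separable stable continuous trace algebra over $X$ whose Dixmier--Douady class $\delta$ generates $H^3(X,\Z)$.
Then $Z$ is $\KK$-contractible and $Z\not\sim Z^\op$.
\end{lemma}
\begin{proof}
The cohomology of $X$ is concentrated in degrees $0$ and $3$.
In the spectral sequence converging to $\K_*(Z)$, the differential $H^0\to H^3$ is multiplication by $\pm\delta$ \cite{Rosenberg}.
Hence $\K_*(Z)=0$, and $Z$ is $\KK$-contractible by the UCT.

The class of $Z^\op$ is $-\delta$.
A Morita equivalence $Z\sim Z^\op$ would therefore give an orientation reversing homeomorphism of $X$ (see \cite{RW}).
No such map exists, because the Casson invariant of $X$ is $\pm1$ and changes sign with the orientation \cite{AM}.
\end{proof}

The next lemma adapts the choice of $\F$ in \cite[Section 2]{MS2}.

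\begin{lemma}\label{lem:F}
Let $\B$ be a unital Kirchberg algebra and $D$ a separable stable exact $\KK$-contractible $C^*$-algebra.
There are an exact algebra $\F$ as in Section \ref{sec:review} and a $\KK$-equivalence from $\F$ to $\B$ taking $[f]_0$ to $[1_\B]_0$, such that $J(\F,B)\cong J(D,B)$ for every unital separable $B$.
\end{lemma}
\begin{proof}
Let $C_\B$ be the mapping cone of $\bbC\to\B$.
Choose a unital separable nuclear algebra $Q$ whose suspension $SQ$ is $\KK$-equivalent to $C_\B$ \cite[Proposition 8.4.5]{Rordam}.
Since $D$ is stable, there is a unital homomorphism $Q\to\M(D)$.
It defines a split extension
\[
0\to D\to Q'\to Q\to0
\]
with $Q'$ unital, and $Q'\to Q$ is a $\KK$-equivalence.

The evaluation $C_\B\to\bbC$ now gives a class in $\KK(SQ',\bbC)$.
Represent it by a semisplit extension
\[
0\to\calK\to\F\to Q'\to0.
\]
We may take the extension essential and unital: add a faithful trivial extension, and cut down by a projection lifting the image of $1$ under the Busby map.
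In the triangulated category $\KK$ \cite{MN}, the exact triangles containing $SQ'\to\bbC\to\F$ and $C_\B\to\bbC\to\B$ have isomorphic first arrows.
So there is a $\KK$-equivalence from $\F$ to $\B$ compatible with the maps from $\bbC$, which are $[f]_0$ and $[1_\B]_0$.

Exactness passes to semisplit extensions, so $\F$ is exact.
Since $\calK$ and $Q$ are nuclear, Lemma \ref{lem:J} (iii) gives $J(\F,B)\cong J(Q',B)\cong J(D,B)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
Let $C=C_r^*(\SL_3(\Z))$.
It is exact \cite{BO}, has a unique tracial state \cite{BCH}, and is isomorphic to $C^\op$.
Take $Z$ from Lemma \ref{lem:poincare} and apply Lemma \ref{lem:F} to $D=C\otimes Z$.
By Proposition \ref{prop:known}, the algebra $\A=\A_\F$ is exact and satisfies (i).

Put $J_0=J(C,C)$.
Proposition \ref{prop:hereditary} and Lemma \ref{lem:J} give
\[
J(\A,C)\sim J_0\otimes Z,\qquad
J(\A^\op,C)\cong J(\A,C)^\op\sim J_0^\op\otimes Z^\op.
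\]
If $\A\sim\A^\op$, these two algebras are Morita equivalent.
Lemmas \ref{lem:kazhdan} and \ref{lem:cancel} then give $Z\sim Z^\op$, contrary to Lemma \ref{lem:poincare}.
\end{proof}

\section{Twisted algebras of a fibre product}\label{sec:fibre}

In this section we construct a twisted group algebra whose opposite admits no nonzero homomorphism into matrices over the associated II$_1$ factor.

Let $W=\mathfrak{sl}_3(\Z)$, with the symmetric form $q(a,b)=\operatorname{tr}(ab)$.
On $W\otimes\R$ this form has signature $(5,3)$.
Let $\Pi\subset\SL_3(\Z)$ be the congruence subgroup of level $3$, acting on $W$ by conjugation, and put
\[
V=W\oplus W\oplus W,\qquad G=V\rtimes\Pi.
\]
The group $G$ is torsion free and finitely presented.
It is a lattice in $(V\otimes\R)\rtimes\SL_3(\R)$, which has property (T) because $V\otimes\R$ has no nonzero fixed vector \cite{Wang}.
So $G$ has property (T).
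Since $q$ is $\Pi$-invariant, the formula
\[
c_k((v,h),(v',h'))=q(v_{k+1},h\cdot v'_{k+2}),\qquad k\in\Z/3,
\]
defines a normalized $2$-cocycle $c=(c_1,c_2,c_3)$ on $G$ with values in $\Z^3$.
For commuting $a,b\in G$ put $\Theta(a,b)=c(a,b)-c(b,a)$.

\begin{lemma}\label{lem:group}
Let $G_0\subset G$ have finite index, and let $\delta:G_0\to G$ be a homomorphism.
Then there are $a,b\in V\cap G_0$ such that
\[
\Theta(a,b)+\Theta(\delta(a),\delta(b))\ne0.
\]
\end{lemma}
\begin{proof}
Put $V_0=V\cap G_0$ and $V_1=V_0\cap\delta^{-1}(V)$.
The group $V_0/V_1$ embeds in $\Pi$, which acts freely and properly on $\SL_3(\R)/\mathrm{SO}(3)\cong\R^5$.
So its rank is at most $5$.
On the other hand, $V_1$ is normal in $G_0$, and the image of $G_0$ in $\SL_3(\R)$ is Zariski dense.
Hence $V_1\otimes\R$ is an $\SL_3(\R)$-submodule of $V\otimes\R$, and its codimension is a multiple of $8$.
Thus $V_1$ has finite index in $V$, and $\delta|_{V_1}$ extends to a linear map $T$ on $V\otimes\R$.

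Suppose that the conclusion fails.
Then $\Theta_k(Ta,Tb)=-\Theta_k(a,b)$ for all $k$, where
\[
\Theta_k(a,b)=q(a_{k+1},b_{k+2})-q(b_{k+1},a_{k+2}).
\]
The radical of $\Theta_k$ is the $k$-th summand.
It follows that $T$ is injective, and hence bijective, and that it preserves each summand.
Write $T=T_1\oplus T_2\oplus T_3$.
Then $q(T_ia,T_jb)=-q(a,b)$ whenever $i\ne j$.
Taking $i=1$ gives $T_2=T_3$, so that $q(T_2a,T_2b)=-q(a,b)$.
This is impossible for a form of signature $(5,3)$.
\end{proof}

By Ollivier and Wise \cite{OW}, every finitely presented group is the quotient of a torsion free hyperbolic group by a nontrivial normal subgroup with property (T).
Fix such an extension $1\to\Gamma_0\to\Gamma\to G\to1$, and form the fibre product
\[
\Lambda=\{(g_1,g_2)\in\Gamma\times\Gamma\mid g_1\Gamma_0=g_2\Gamma_0\},
\qquad \Lambda_0=\Gamma_0\times\Gamma_0.
\]
Let $\pi_1,\pi_2:\Lambda\to\Gamma$ be the coordinate maps and $\rho:\Lambda\to\Lambda/\Lambda_0=G$ the quotient map.
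The groups $\Lambda_0$ and $\Lambda$ have property (T), and $\Gamma_0$ is nonamenable.
Nontrivial elements of $\Gamma$ have cyclic centralizers, so all nontrivial conjugacy classes of $\Lambda$ are infinite.
As a subgroup of $\Gamma\times\Gamma$, the group $\Lambda$ is exact.

For $t\in\R^3$ put $\omega_t(g,h)=\exp(2\pi i\,t\cdot c(\rho(g),\rho(h)))$, and let
\[
C_t=C_r^*(\Lambda,\omega_t),\qquad N_t=C_t''\subset B(\ell^2(\Lambda)).
\]
Then $N_t$ is a II$_1$ factor.
The algebra $C_t$ is exact, being stably isomorphic to a reduced crossed product $\calK\rtimes_r\Lambda$.
The map $u_g\mapsto u_g^*$ gives $C_{-t}\cong C_t^\op$.

The cocycle is trivial when either argument lies in $\Lambda_0$.
Thus $C_t$ contains $C_r^*(\Lambda_0)$, and $N_t$ contains the group von Neumann algebra $\cR=L(\Lambda_0)$.
The automorphisms $\alpha_g=\operatorname{Ad}u_g$ of these subalgebras do not depend on $t$.
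We write $\Tr$ for the unnormalized trace on matrices over $N_t$.

\begin{proposition}\label{prop:noembedding}
For every $t$ outside a countable union of affine planes in $\R^3$, there is no nonzero homomorphism $C_{-t}\to M_n(N_t)$ for any $n$.
\end{proposition}

The proof needs three lemmas.
We first recall Popa's intertwining theorem (\cite[Theorem 2.1, Corollary 2.3]{Popa}, \cite[Proposition C.1]{Vaes07}).
Let $\cN_1\subset\cN$ be tracial von Neumann algebras with separable preduals, and let $Q\subset p\cN p$ be generated by a group $\mathcal U$ of unitaries.
One writes $Q\prec\cN_1$ if the following equivalent conditions hold.
\begin{itemize}
\item[(a)] There are a normal homomorphism $\psi:Q\to M_m(\cN_1)$ and a nonzero partial isometry $w\in M_{1,m}(p\cN)$ with $xw=w\psi(x)$ for $x\in Q$.
\item[(b)] No sequence $y_k\in\mathcal U$ satisfies $\|E_{\cN_1}(ay_kb)\|_2\to0$ for all $a,b\in\cN$.
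\item[(c)] $Q'\cap p\langle\cN,e_{\cN_1}\rangle p$ contains a nonzero projection of finite trace.
\end{itemize}

Now let $\cN=M_n(N_t)$ and $\pi\in\{\pi_1,\pi_2,\rho\}$.
Let $\cN_\pi$ be the subalgebra of elements whose Fourier series is supported on $\ker\pi$.
For $x\in\cN$ and $s=\pi(g)$, put $x(s)=E_{\cN_\pi}(xu_g^*)u_g$.
Call a norm bounded subset of $\cN$ {\it $\pi$-tight} if the series $\sum_s\|x(s)\|_2^2$ converges uniformly on it.

Finite sets and sums of $\pi$-tight sets are $\pi$-tight.
So are products: truncate the first factor to finitely many $s$, which keeps it norm bounded since $\|x(s)\|\le\|x\|$, and then truncate the second.
A $\pi_j$-tight set is $\rho$-tight.
A set which is both $\pi_1$-tight and $\pi_2$-tight is $\|\cdot\|_2$-precompact.
Recall also that a tracial von Neumann algebra $Q$ is atomic if and only if its unit ball $(Q)_1$ is $\|\cdot\|_2$-compact.
The first lemma is a variant of \cite[Section 2]{Vaes13}.

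\begin{lemma}\label{lem:tight}
Let $Q\subset p\cN p$ be generated by a group $\mathcal U$ of unitaries.
\begin{enumerate}
\item If $Q\prec\cN_\pi$, there is a nonzero projection $z\le p$, commuting with the normalizer of $Q$ in $p\cN p$, such that $(Q)_1z$ is $\pi$-tight.
\item If $\mathcal Uz$ is $\pi$-tight for a nonzero projection $z\le p$, then $Q\prec\cN_\pi$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The elements $y\in Q'\cap p\cN p$ for which $(Q)_1y$ is $\pi$-tight form an ideal of $Q'\cap p\cN p$.
This ideal is invariant under the normalizer of $Q$ and closed under bounded $\|\cdot\|_2$-limits.
With $w$ as in (a), it contains $ww^*$, because $xww^*=w\psi(x)w^*$.
Let $z$ be its unit.

(ii) A sequence as in (b) would satisfy $\|(y_kz)(s)\|_2\to0$ for every $s$, while $\|y_kz\|_2=\|z\|_2$.
This contradicts tightness.
\end{proof}

\begin{lemma}\label{lem:dichotomy}
Let $Q_1,Q_2\subset p\cN p$ be commuting von Neumann subalgebras with unit $p$, where $Q_2$ is generated by a unitary representation of $\Gamma_0$.
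For each $j=1,2$, we have $Q_1\prec\cN_{\pi_j}$ or $Q_2\prec\cN_{\pi_j}$.
\end{lemma}
\begin{proof}
Consider the trace preserving embedding
\[
\Delta:\cN\to\widetilde\cN=\cN\,\overline\otimes\,L(\Gamma),\qquad
\Delta(x)=\sum_{s\in\Gamma}x(s)\otimes\lambda_s,
\]
where $x(s)$ is defined by $\pi_j$.
If $\|y_k(s)\|_2\to0$ for all $s$, then all Fourier coefficients of $\Delta(y_k)$ over $\cN\otimes1$ tend to $0$.
By (b), $Q\not\prec\cN_{\pi_j}$ therefore implies $\Delta(Q)\not\prec\cN\otimes1$.

Suppose that $Q_1\not\prec\cN_{\pi_j}$.
By \cite[Corollary F.14]{BO}, some abelian von Neumann subalgebra $A\subset Q_1$ with unit $p$ satisfies $A\not\prec\cN_{\pi_j}$.
We apply the following case of a theorem of Popa and Vaes \cite[Theorem 1.4]{PoV}: if $\Gamma$ is hyperbolic and an amenable subalgebra $A_1$ of a corner of $\widetilde\cN$ satisfies $A_1\not\prec\cN\otimes1$, then its normalizer generates an algebra which is amenable relative to $\cN\otimes1$.

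Taking $A_1=\Delta(A)$, we see that $\Delta(Q_2)$ is amenable relative to $\cN\otimes1$.
So the conjugation representation of $\Gamma_0$ on $\Delta(p)L^2\langle\widetilde\cN,e_{\cN\otimes1}\rangle\Delta(p)$ has almost invariant vectors \cite[Theorem 2.1]{OP10}.
By property (T) it has a nonzero invariant vector.
A spectral projection of the absolute value of this vector satisfies (c).
Hence $\Delta(Q_2)\prec\cN\otimes1$, and so $Q_2\prec\cN_{\pi_j}$.
\end{proof}

The following argument is modelled on unique prime factorization \cite{OP04}.

\begin{lemma}\label{lem:locate}
Let $\psi:C_r^*(\Lambda_0)\to\cN$ be a nonzero homomorphism.
Put $p=\psi(1)$, and let $Q\subset p\cN p$ be the weak closure of the range.
Then $Q\prec\cN_\rho=M_n(\cR)$, and $Q'\cap p\cN p$ is atomic.
\end{lemma}
\begin{proof}
Let $Q_1,Q_2\subset Q$ be generated by the two copies of $\Gamma_0$.
They are diffuse, because $C_r^*(\Gamma_0)$ has no nonzero finite dimensional representation.

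Suppose that $Q'\cap p\cN p$ is not atomic.
After cutting $\psi$ by a projection of this algebra, we may assume that it contains a unital diffuse abelian subalgebra $Q_3$.
Fix $j\in\{1,2\}$, distinct $i,i'\in\{1,2,3\}$, and a nonzero projection $z\le p$ commuting with $Q_1,Q_2,Q_3$.
Apply Lemmas \ref{lem:dichotomy} and \ref{lem:tight} (i) to $Q_iz$ and $Q_{i'}z$.
We obtain a nonzero $z'\le z$, again commuting with all three algebras, such that $(Q_i)_1z'$ or $(Q_{i'})_1z'$ is $\pi_j$-tight.

Doing this in turn for all choices of $j,i,i'$, we reach a nonzero $z$ such that, for each $j$, at most one of the three sets $(Q_i)_1z$ fails to be $\pi_j$-tight.
Then one of them is tight for both $j$, and hence precompact.
This contradicts diffuseness, and proves the second assertion.

Now run the same procedure for the original $\psi$, with $Q_1,Q_2$ only.
For each $j$, one of $(Q_1)_1z$ and $(Q_2)_1z$ is $\pi_j$-tight, and neither is tight for both $j$.
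Hence each is tight for some $j$, and so is $\rho$-tight.
Their product contains $\{\psi(u_k)z\mid k\in\Lambda_0\}$, and Lemma \ref{lem:tight} (ii) applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:noembedding}]
Call a nonzero homomorphism $\psi:C_r^*(\Lambda_0)\to M_m(\cR)$ {\it irreducible} if its relative commutant in $\psi(1)M_m(\cR)\psi(1)$ is $\bbC\psi(1)$.
Call two such maps equivalent if they are conjugate by a partial isometry over $\cR$.
A nonzero intertwiner over $\cR$ between irreducible maps, supported on their units, is a multiple of such a partial isometry.

{\it Step 1: There are only countably many equivalence classes.}

This is the separability argument of Connes \cite{Connes80}.
Otherwise, for some $m$, there are uncountably many inequivalent irreducible maps into $M_m(\cR)$ with $\Tr\psi(1)\ge1/m$.
Among them we find $\psi\ne\psi'$ which are as close as we wish in $\|\cdot\|_2$ on $1$ and on the generators of $\Lambda_0$.
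The vector $\psi(1)\psi'(1)$ then has norm bounded below, and it is almost invariant under $\eta\mapsto\psi(u_k)\eta\psi'(u_k)^*$.
Property (T) gives a nonzero invariant vector, whose polar part intertwines $\psi'$ and $\psi$.
This is a contradiction.

{\it Step 2: Data which do not depend on $t$.}

For $x=(g,h)\in\Lambda\times\Lambda$ put $x\psi=\alpha_h\circ\psi\circ\alpha_g^{-1}$.
Fix a representative $\psi$ of each class.
For each $x$ stabilizing the class, fix a partial isometry $z_x\in M_m(\cR)$ with
\[
z_x^*z_x=\psi(1),\qquad z_x\psi(\cdot)z_x^*=x\psi.
\]
For $x=(k,l)\in\Lambda_0\times\Lambda_0$ we can and do take $z_x=u_l\psi(u_k)^*$.
Thus $G\times G$ acts on the classes.
Let $\Sigma\subset G\times G$ be the stabilizer of $[\psi]$.
For $x=(g,h)$ and $y$ lying over $\Sigma$, irreducibility gives
\begin{equation}\label{eq:mu}
\alpha_h(z_y)z_x=\mu(x,y)z_{xy},\qquad|\mu(x,y)|=1.
\end{equation}

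Whenever $\Sigma$ is the graph of a homomorphism $\delta:G_0\to G$ with $[G:G_0]<\infty$, fix $a,b$ as in Lemma \ref{lem:group}.
Fix also lifts $x_0,y_0\in\Lambda\times\Lambda$ of $(a,\delta(a))$ and $(b,\delta(b))$, and put
\[
\beta=\Theta(a,b)+\Theta(\delta(a),\delta(b))\in\Z^3\setminus\{0\}.
\]

{\it Step 3: A homomorphism $C_{-t}\to M_n(N_t)$ singles out such a class.}

Let $\theta:C_{-t}\to M_n(N_t)$ be nonzero, and put $v_g=\theta(u_g)$.
For irreducible $\psi$ define
\[
\X(\psi)=\{\eta\in M_{n,m}(N_t)\psi(1)\mid v_k\eta=\eta\psi(u_k)\text{ for all }k\in\Lambda_0\}.
\]
By Lemma \ref{lem:locate} and (a), the restriction of $\theta$ to $C_r^*(\Lambda_0)$ has a nonzero intertwiner with a homomorphism into some $M_m(\cR)$.
The relative commutant of the latter over $N_t$ is atomic by the same lemma, and hence so is its relative commutant over $\cR$.
Cutting by a suitable minimal projection, we find one of our representatives $\psi$ with $\X(\psi)\ne0$.

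We claim that $\Sigma\cap(1\times G)$ is trivial.
Suppose that $x=(1,h)$ stabilizes $[\psi]$ and $h\notin\Lambda_0$.
Then $u_h^*z_x$ is a unitary of $\psi(1)M_m(N_t)\psi(1)$ commuting with $\psi$.
Its nonzero powers have trace $0$, since $G$ is torsion free.
So it generates a diffuse algebra, contrary to Lemma \ref{lem:locate}.

Let $\eta_i\in\X(\psi_i)$, $i=1,2$, with $\psi_i$ irreducible.
For $h\in\Lambda$, the matrix $E_\cR(\eta_1^*\eta_2u_h^*)$ intertwines $(1,h)\psi_2$ and $\psi_1$.
Hence $\eta_1^*\eta_2=0$ if $[\psi_1]$ and $[\psi_2]$ lie in different $(1\times G)$-orbits.
If $\psi_1=\psi_2=(g,1)\psi$, the claim gives $\eta_1^*\eta_2\in\bbC\psi(1)$, which defines an inner product.

Let $G_0$ be the projection of $\Sigma$ to the first coordinate, and let $g_i\in\Lambda$ represent $G/G_0$.
The classes of the $(g_i,1)\psi$ lie in different $(1\times G)$-orbits, and $\X((g_i,1)\psi)=v_{g_i}\X(\psi)$.
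Orthonormal families in these spaces therefore consist of partial isometries with initial projection $\psi(1)$, all of whose ranges are mutually orthogonal.
Taking traces, we get
\[
[G:G_0]\cdot\dim\X(\psi)\cdot\Tr\psi(1)\le n.
\]
So $\X(\psi)$ is finite dimensional, and $\Sigma$ is a graph as in Step 2.

{\it Step 4: The constraint on $t$.}

For $x=(g,h)$ lying over $\Sigma$, define an invertible operator on $\X(\psi)$ by
\[
\kappa_x\eta=v_g\,\eta\,u_h^*z_x.
\]
For $y=(g',h')$ put $\Omega(x,y)=\omega_t(g,g')\omega_t(h,h')$.
We have $v_gv_{g'}=\overline{\omega_t(g,g')}v_{gg'}$ and $u_{h'}^*u_h^*=\overline{\omega_t(h,h')}u_{hh'}^*$.
Together with \eqref{eq:mu}, this gives
\[
\kappa_x\kappa_y=\overline{\Omega(x,y)}\,\mu(x,y)\,\kappa_{xy}.
\]
Moreover $\kappa_x=\id$ for $x\in\Lambda_0\times\Lambda_0$.
The commutator $r=x_0y_0x_0^{-1}y_0^{-1}$ lies in this subgroup, so $\kappa_{y_0x_0}=\mu(r,y_0x_0)\kappa_{x_0y_0}$.
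It follows that
\[
\kappa_{x_0}\kappa_{y_0}=\mu_0\,e^{-2\pi i\,t\cdot\beta}\,\kappa_{y_0}\kappa_{x_0},
\]
where $\mu_0$ depends only on the data of Step 2.
Taking determinants, we see that $\mu_0e^{-2\pi i\,t\cdot\beta}$ is a root of unity.
For each of the countably many $\psi$, this confines $t$ to countably many affine planes.
\end{proof}

\section{Central vectors and $\KK$-equivalence}

We keep the notation of Section \ref{sec:fibre}.
For $s\in\R^3$, let $P_s\in C_s\omax C_s^\op$ be the projection \eqref{eq:kazhdan}.
Say that a separable $C^*$-algebra $D$ {\it carries} $C_s$ if
\[
(\phi\otimes\id)(P_s)\ne0\quad\text{for some homomorphism }\phi:C_s\to\M(\calK\otimes D).
\]
Equivalently, there are such a $\phi$ and a nondegenerate representation of $D\omax C_s^\op$ on a Hilbert space $\mathfrak H$ for which $\ell^2\otimes\mathfrak H$ contains a nonzero $C_s$-central vector.
This property depends only on $\calK\otimes D$.
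We denote by $e_n$ the projection onto the first $n$ coordinates of $\ell^2$.

\begin{lemma}\label{lem:index}
If the unit of $\KK(C_s,C_s)$ factors through $D$, then $D$ carries $C_s$.
\end{lemma}
\begin{proof}
Let $(E,\phi,F)$ be a Kasparov $(C_s,C_s)$-module.
Let $P$ be the projection of $E\otimes_{C_s}L^2(N_s)$ onto its central vectors.
We first show that
\begin{equation}\label{eq:compact}
kP\text{ is a compact operator for every }k\in\calK(E).
\end{equation}
By the stabilization theorem, $E$ is a direct summand of $\ell^2\otimes C_s$, so vectors are columns over $L^2(N_s)$.
For central $\xi,\eta$, the element $\xi^*\eta\in L^1(N_s)$ commutes with every $u_g$.
Since $N_s$ is a factor, it is the scalar $\langle\eta,\xi\rangle$.
An orthonormal basis $(\xi_\alpha)$ of the range of $P$ thus consists of isometric columns with mutually orthogonal ranges.
Therefore
\[
\sum_\alpha\|e_n\xi_\alpha\|^2=\sum_\alpha\Tr(e_n\xi_\alpha\xi_\alpha^*)\le n.
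\]
So $e_nP$ is Hilbert--Schmidt.
As $ke_n\to k$ in norm, \eqref{eq:compact} follows.

By \eqref{eq:kazhdan}, $P$ is a norm limit of linear combinations of operators $\xi\mapsto\phi(a)\xi b$.
The operator $F$ commutes with the right action, and $[F,\phi(a)]\in\calK(E)$.
Hence $(1-P)FP=[F,P]P$ is compact by \eqref{eq:compact}.
So is $(F^2-1)P=(F^2-1)\phi(1)P$.
Thus $PFP$ is an odd operator on the range of $P$ whose square is the identity modulo compact operators.

Let $\deg(E,\phi,F)$ be the Fredholm index of the part of $PFP$ mapping even vectors to odd vectors.
This integer is additive, is invariant under unitary equivalence and operator homotopy, and vanishes on degenerate modules.
It therefore depends only on the $\KK$-class \cite[Theorem 18.5.3]{Blackadar}.
On the unit $(C_s,\id,0)$ it equals $1$, because the central vectors of $L^2(N_s)$ are the scalars.

If the unit factors through $D$, it is represented on a module $E_1\otimes_DE_2$, where $E_1$ is a countably generated Hilbert $D$-module with a left action of $C_s$ \cite[Theorem 18.4.3]{Blackadar}.
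Since the degree is $1$, there is a nonzero central vector in $E_1\otimes_D\mathfrak H$, where $\mathfrak H$ is the essential subspace for $D$ of $E_2\otimes_{C_s}L^2(N_s)$.
Embedding $E_1$ as a direct summand of $\ell^2\otimes D$ finishes the proof.
\end{proof}

When $D=C_t$, the representation on $\mathfrak H$ need not extend to $N_t$.
We get around this with rapid decay and the spectral radius trick of \cite{CHH}.
Hyperbolic groups and their finite products have rapid decay (\cite{dlH}, \cite{Jolissaint}), and $\|\sum a_gu_g\|\le\|\sum|a_g|\lambda_g\|$.
Hence for each $n$ there is a constant $b$ such that
\begin{equation}\label{eq:RD}
\|x\|^2\le b(1+r)^b\|x\|_2^2
\end{equation}
for all $x\in M_n(C_t)$ supported in the ball of radius $r$ of $\Gamma\times\Gamma$.

\begin{lemma}\label{lem:normal}
If $C_t$ carries $C_s$, there is a nonzero homomorphism $C_s\to M_m(N_t)$ for some $m$.
\end{lemma}
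\begin{proof}
Take $\phi$, $\mathfrak H$ and a central unit vector $\xi\in\ell^2\otimes\mathfrak H$ as in the definition.
Let $w_1,\dots,w_d\in C_s$ be as in \eqref{eq:kazhdan}, and put $x_i=e_n\phi(w_i)e_n\in M_n(C_t)$.
Consider the self-adjoint operators
\[
Y_n\zeta=\frac1d\sum_ix_i\zeta w_i^*\ \text{ on }\bbC^n\otimes\mathfrak H,
\qquad
T_n\eta=\frac1d\sum_ix_i\eta x_i^*\ \text{ on }L^2(M_n(N_t)).
\]
We claim that $\|Y_n\|^2\le\|T_n\|$.
Both sides are norm continuous in the $x_i$.
So, for this inequality, we may assume that the $x_i$ are supported in a ball of radius $r$, with the same pairing under adjoints.
For $\mathbf i\in\{1,\dots,d\}^k$ put $x_{\mathbf i}=x_{i_1}\cdots x_{i_k}$.
By the Cauchy--Schwarz inequality and \eqref{eq:RD},
\begin{align*}
\|Y_n\|^{2k}=\|Y_n^k\|^2
&\le d^{-k}\sum_{\mathbf i}\|x_{\mathbf i}\|^2
\le b(1+kr)^b\,d^{-k}\sum_{\mathbf i}\Tr(x_{\mathbf i}x_{\mathbf i}^*)\\
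&=b(1+kr)^b\langle T_n^k1,1\rangle
\le nb(1+kr)^b\|T_n\|^k.
\end{align*}
Taking $k$-th roots and letting $k\to\infty$, with $n$ fixed, proves the claim.

Since $\langle Y_ne_n\xi,e_n\xi\rangle\to1$, we get $\|T_n\|\to1$.
Regard $\phi$ as a map into $N^\infty=B(\ell^2)\,\overline\otimes\,N_t$.
Each $T_n$ is a compression of the operator
\[
T\eta=\frac1d\sum_i\phi(w_i)\eta\phi(w_i)^*
\]
on $L^2(N^\infty)$, so $\|T\|=1$.
The operator $T$ is supported on $\phi(1)L^2(N^\infty)\phi(1)$.
There it is an average of the unitary representation $g\mapsto\operatorname{Ad}\phi(u_g)$ over a symmetric generating set containing the identity.
Hence $1$ lies in its spectrum, and property (T) gives a nonzero invariant vector $\eta$.

Some spectral projection $p\le\phi(1)$ of $\eta\eta^*$ is nonzero and has finite trace, and it commutes with $\phi(C_s)$.
Since $N_t$ is a factor, $pN^\infty p$ embeds in some $M_m(N_t)$.
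The map $a\mapsto\phi(a)p$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Fix $t$ as in Proposition \ref{prop:noembedding}.
By Lemma \ref{lem:normal}, $C_t$ does not carry $C_{-t}$.
Put
\[
\F=\calK(\ell^2(\Lambda))+C_t,\qquad\A=\A_\F.
\]
A II$_1$ factor contains no nonzero compact operator, so $\F$ is a split extension of $C_t$ by $\calK$.
Thus $\F$ and $\A$ are exact.
Since $\A\sim\OHF$, it suffices to prove (i) and (ii) for $\OHF$.

Let $Z$ be as in (ii), and put $D=\OHF\otimes Z$ and $B=C_{-t}^\op$.
We claim that $D$ does not carry $C_{-t}$.
Tensor the map $\gamma$ of Corollary \ref{cor:gamma} with a faithful unital representation of $Z$ on $\ell^2$.
This gives a unital homomorphism $\gamma_Z:D\to\M(\calK\otimes C_t)$ such that $\gamma_Z\otimes\id$ is injective on $J(D,B)=J(\OHF,B)\otimes Z$.

Suppose that $\phi:C_{-t}\to\M(\calK\otimes D)$ satisfies $(\phi\otimes\id)(P_{-t})\ne0$.
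By Lemma \ref{lem:kazhdan}, the matrix entries of this projection lie in $J(D,B)$, so they are not all annihilated by $\gamma_Z\otimes\id$.
The homomorphism
\[
(\id_\calK\otimes\gamma_Z)\circ\phi:C_{-t}\to\M(\calK\otimes\calK\otimes C_t)
\]
then shows that $C_t$ carries $C_{-t}$.
This contradiction proves the claim.

(i) The algebra $C_t$ is a retract of $\F$, which is $\KK$-equivalent to $\OHF$.
Taking opposites, we see that the unit of $\KK(C_{-t},C_{-t})$ factors through $(\OHF)^\op$.
By Lemma \ref{lem:index} and the claim for $Z=\bbC$, it does not factor through $\OHF$.
So these two algebras are not $\KK$-equivalent.

(ii) The inclusion $C_t\subset D$ has a unital completely positive left inverse, obtained from a state on $Z$, the expectation $E_\F$ and the quotient map $\F\to C_t$.
The same holds for $C_{-t}\cong C_t^\op\subset D^\op$.
Hence $C_{-t}\omax B\to D^\op\omax B$ is injective, and $D^\op$ carries $C_{-t}$.
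By the claim, $D\not\sim D^\op$.
\end{proof}

\begin{remark}
The proof works for Lebesgue almost every $t\in\R^3$, but it does not exhibit a particular value.
The proof of Theorem \ref{thm:main1} involves no such generic choice.
\end{remark}

\section{Examples}

{\bf 1.} Algebras which remember a manifold:

Let $C=C_r^*(\SL_3(\Z))$.
For a closed connected $3$-manifold $X$, represent $C\otimes C(X)$ faithfully and unitally on $H$ with no nonzero compact operators, and put $\F_X=\calK(H)+C\otimes C(X)$.
By Proposition \ref{prop:hereditary} and Lemma \ref{lem:J},
\[
J(\A_{\F_X},C)\sim J(C,C)\otimes C(X).
\]
By Lemma \ref{lem:cancel}, the simple algebra $\A_{\F_X}$ determines $X$ up to homeomorphism.
The lens spaces $L(7,1)$ and $L(7,2)$ are homotopy equivalent but not homeomorphic.
They give two algebras which are $\KK$-equivalent, compatibly with the classes of the units, but not Morita equivalent.
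So the independence of the generating subalgebra in \cite[Theorem 1.1 (ii)]{MS2} has no analogue for exact algebras.

\medskip

{\bf 2.} A stably finite algebra:

For $t$ as in Proposition \ref{prop:noembedding}, Lemmas \ref{lem:index} and \ref{lem:normal} show that the exact algebra $C_t$, which has a faithful trace, is not $\KK$-equivalent to $C_t^\op\cong C_{-t}$.
The cocycles $\omega_t$ and $\omega_{-t}$ are joined by a continuous path of cocycles.
Thus the $\KK$-class of a reduced twisted group algebra is not a homotopy invariant of the cocycle.

\medskip

{\bf 3.} An $\O_2$-absorbing algebra:

Let $\A$ be as in Theorem \ref{thm:main2}.
Then $\A\otimes\O_2$ is unital, separable, exact, simple and $\KK$-contractible, and it absorbs $\O_2$ tensorially.
A nuclear algebra with these properties is isomorphic to $\O_2$ (see \cite{Rordam}), whereas $\A\otimes\O_2$ is not even Morita equivalent to its own opposite.

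\end{document}
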